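\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cl}{Cl}

\begin{document}

\title[Spectrum-preserving maps]{Spectrum-preserving maps and automorphisms of the spectral ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega_n$ be the set of complex $n\times n$ matrices of spectral radius less than $1$, and let $F:\Omega_n\to\Omega_n$ be a holomorphic map that preserves the spectrum. We show that $F(X)=u(X)G(X)u(X)^{-1}$, where $u:\Omega_n\to SL_n(\C)$ is holomorphic and $G(X)$ is $X$, the transpose of $X$, or the companion matrix of $X$. Hence every automorphism of $\Omega_n$ is a global holomorphic conjugation, up to a M\"obius map and transposition. This settles a question going back to Ransford and White in 1991. Such a conjugation was known to exist near cyclic matrices, and locally when $n=2$. We obtain the same three forms for polynomial maps over any field, and for holomorphic maps of a simple Lie algebra that preserve its invariant polynomials.
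\end{abstract}

\thanks{2020 {\em Math. Subj. Class.} Primary 32M17, 15A86. Secondary 13C40, 17B20.}

\maketitle

\section{Introduction}

Let $U$ be a domain in the space $M_n$ of complex $n\times n$ matrices. A holomorphic map $F:U\to M_n$ is called {\it spectrum-preserving} if $\sigma(F(X))=\sigma(X)$ for all $X\in U$. As matrices with $n$ distinct eigenvalues are dense, this means that $F(X)$ and $X$ always have the same characteristic polynomial. The linear maps with this property are the similarities, possibly composed with transposition \cite{MM}. Nonlinear ones arise in the study of the {\it spectral ball}
$$\Omega_n=\{X\in M_n\mid \sigma(X)\subset\{z\in\C\mid |z|<1\}\}.$$
Ransford and White \cite{RW} showed in 1991 that a holomorphic self-map $F$ of $\Omega_n$ with $F(0)=0$ and $F'(0)={\rm id}$ preserves the spectrum, and they reduced the description of the automorphisms of $\Omega_n$ to those normalized in this way. Is a normalized automorphism necessarily a {\it holomorphic conjugation}, that is, of the form
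$$F(X)=u(X)Xu(X)^{-1}$$
with $u:\Omega_n\to GL_n(\C)$ holomorphic?

Ransford and White proposed that such a $u$ exists and that it can even be taken constant on similarity classes. Kosi\'nski \cite{Kos1} disproved the second assertion, but his counterexamples are holomorphic conjugations. The first assertion has been approached in several steps. Baribeau and Ransford \cite{BR} proved that $F(X)$ is similar to $X$ for each $X$. Rostand \cite{Ros} found a holomorphic $u$ near each matrix with $n$ distinct eigenvalues, and Thomas \cite{Tho} near each cyclic matrix. For $n=2$, Kosi\'nski \cite{Kos2} found one near every point, and asked when such local conjugations give a global one. He also exhibited a dense subgroup of ${\rm Aut}(\Omega_2)$ generated by M\"obius maps, transposition and explicit conjugations, and Andrist and Kutzschebauch \cite{AK} extended this to every $n$. Density does not answer the question, since a sequence of conjugations can converge while the conjugating matrices diverge. As far as we know, the existence of a global $u$ has remained open for every $n\ge2$.

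Our main goal is to prove that it exists (Theorem \ref{ball}). In fact we classify all holomorphic spectrum-preserving maps, injective or not, on every pseudoconvex domain that is star-shaped about $0$. Each of them has exactly one of the forms
$$u(X)Xu(X)^{-1},\qquad u(X)X^{\T}u(X)^{-1},\qquad u(X)C(X)u(X)^{-1},$$
where $C(X)$ is the companion matrix of the characteristic polynomial of $X$ (Theorem \ref{hol}). The same holds for polynomial maps over any field, with $u$ polynomial (Theorem \ref{pol}). Unlike the recent classifications of continuous preservers (see \cite{Chi}), these results do not assume that commutativity is preserved.

The method comes from the work of Bre\v sar and \v Spenko \cite{BS} on functional identities. They regard a polynomial map on matrices as a single matrix over a polynomial ring, and they determine the centralizer of the generic matrix $Y$ from the fact that the ring obtained by adjoining $Y$ is integrally closed. Our starting point is that this ring depends only on the characteristic polynomial, so that their argument applies to $F(Y)$ as well as to $Y$. It supplies a short free resolution, from which we deduce that every infinitesimal isospectral deformation of $F$ is a commutator. Such deformations can then be integrated.

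In Section \ref{s7} we pass from matrices to an arbitrary complex simple Lie algebra, and describe the holomorphic maps that preserve all invariant polynomials (Theorem \ref{lie}). The linear case of this problem is treated in \cite{Sch}, and the infinitesimal case in \cite{Dix}.

Throughout, $n\ge2$ and $k$ is a field of any characteristic.

\section{Preliminaries from commutative algebra}\label{s2}

Let $Y=(\xi_{ij})$ be the generic $n\times n$ matrix over $k$, and put
$$c(t)=\det(t-Y)=t^n+c_1t^{n-1}+\dots+c_n.$$
The companion matrix $C$ of $c(t)$ has ones on the subdiagonal, last column $(-c_n,\dots,-c_1)^{\T}$, and zeros elsewhere. A matrix over a field is {\it cyclic} if it has a cyclic vector. Equivalently, the $(n-1)$-minors of its characteristic matrix are coprime. The centralizer of a cyclic matrix has dimension $n$ and consists of the polynomials in that matrix.

In this section $R$ is $k[\xi]$, or $k[[\xi]]$, or (with $k=\C$) the ring of germs of holomorphic functions at a point of $M_n$ or of $M_n\times\C$. In the last case the $\xi_{ij}$ are the coordinates on $M_n$. Each of these rings is a regular domain, is flat over $k[\xi]$, and carries the derivations $\partial/\partial\xi_{ij}$. We call $A\in M_n(R)$ {\it isospectral} if $\det(t-A)=c(t)$.

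For an $n\times n$ matrix $Z$, let $I(Z)$ be the ideal generated by its $(n-1)$-minors. We need two standard facts \cite[Chapter 2]{BV}. Over a Noetherian ring, every minimal prime over $I(Z)$ has height at most $4$. If $Z$ is a generic matrix over a field, then $I(Z)$ is a prime of height $4$. The entries of $t-Y$, together with $t$, are free generators of $k[\xi,t]$, so the second fact applies to $t-Y$. By flatness, every prime of $R[t]$ containing $I(t-Y)$ has height at least $4$.

\begin{lemma}\label{minors}
If $A\in M_n(R)$ is isospectral, then $I(t-Y)\subseteq I(t-A)$ in $R[t]$. Consequently, $A$ is cyclic over the residue field of every prime of $R$ of height at most $2$.
\end{lemma}

\begin{proof}
Differentiate $\det(t-Y)=\det(t-A)$ with respect to $\xi_{ij}$. Up to sign, the left side gives the $(i,j)$ minor of $t-Y$. The right side gives $-\tr\bigl(\adj(t-A)\,\partial A/\partial\xi_{ij}\bigr)$, which lies in $I(t-A)$. This proves the inclusion.

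If $A$ is not cyclic over the residue field of $\p$, then $I(t-A)$ lies in a prime $\q$ of $R[t]$ over $\p$. Hence $4\le{\rm ht}\,\q\le{\rm ht}\,\p+1$.
\end{proof}

For $R=k[\xi]$ in characteristic $0$ and $A=Y$, the next lemma is \cite[Proposition 2.3 and Lemma 3.1]{BS}. We deduce its second assertion from the first just as is done there.

\begin{lemma}\label{cent}
The ring $S=R[t]/(c(t))$ is integrally closed in its total ring of fractions. If $A\in M_n(R)$ is isospectral, then the centralizer of $A$ in $M_n(R)$ is the free $R$-module with basis $1,A,\dots,A^{n-1}$.
\end{lemma}

\begin{proof}
The ring $S$ is a hypersurface in the regular ring $R[t]$, so it is Cohen--Macaulay. It is regular at every prime that does not contain $I(t-Y)$, because some $\partial c/\partial\xi_{ij}$ is a unit there. The remaining primes have height at least $3$ in $S$. Serre's criterion shows that $S$ is normal.

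Let $K$ be the field of fractions of $R$. By Lemma \ref{minors}, $A$ is cyclic over $K$. Thus its centralizer in $M_n(K)$ is $K[A]\cong K[t]/(c(t))$, the total ring of fractions of $R[A]\cong S$. A matrix in $M_n(R)\cap K[A]$ is integral over $R$ by the Cayley--Hamilton theorem, and so belongs to $R[A]$.
\end{proof}

The case $A=Y$ of the following proposition is, over $\C$, Dixmier's theorem on adjoint vector fields \cite{Dix}. We will need it for matrices $A$ that are not yet known to be similar to $Y$.

\begin{proposition}\label{comm}
Let $A\in M_n(R)$ be isospectral. If $H\in M_n(R)$ satisfies $\tr(\adj(t-A)H)=0$, then $H=[B,A]$ for some $B\in M_n(R)$.
\end{proposition}

\begin{proof}
We have $\adj(t-A)=\sum_{i=0}^{n-1}(A^i+c_1A^{i-1}+\dots+c_i)\,t^{n-1-i}$. The assumption therefore says that $H$ lies in the kernel of
$$\beta:M_n(R)\to R^n,\qquad \beta(H)=\bigl(\tr(A^iH)\bigr)_{0\le i<n}.$$
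Put $N=M_n(R)/[M_n(R),A]$. By Lemma \ref{cent}, $N$ has the free resolution
$$0\to R^n\to M_n(R)\xrightarrow{\ \ad A\ }M_n(R)\to N\to0.$$
By the Auslander--Buchsbaum formula, every associated prime $\p$ of $N$ has height at most $2$. So $A$ is cyclic over the residue field of $\p$, by Lemma \ref{minors}.

Over this field $\beta$ has rank $n$ and $\ad A$ has rank $n^2-n$. It follows that $\ker\beta_\p$ is a direct summand of $M_n(R_\p)$ of rank $n^2-n$. It contains the image of $\ad A$, and equals this image by Nakayama's lemma. Thus the class of $H$ vanishes in $N_\p$ for every associated prime $\p$ of $N$, which means that it is zero.
\end{proof}

\section{Isospectral matrices of power series}\label{s3}

The constant term $A(0)$ of an isospectral matrix $A$ is nilpotent. We first show that only the two extreme Jordan types can occur.

\begin{lemma}\label{origin}
If $A\in M_n(k[[\xi]])$ is isospectral, then $A(0)$ is either zero or cyclic.
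\end{lemma}

\begin{proof}
We work in the local ring $P=k[[\xi,t]]$. The ideal $I=I(t-Y)P$ is extended from a homogeneous prime of height $4$. The associated graded ring of $P/I$ is therefore a domain, and $I$ is itself a prime of height $4$. The $n^2$ minors that generate $I$ are linearly independent forms of the same degree, so $I$ cannot be generated by fewer than $n^2$ elements.

Suppose that $A(0)$ is not cyclic. Then $m=\dim\ker A(0)\ge2$. Invertible row and column operations over $P$ turn $t-A$ into a block diagonal matrix whose blocks are the identity of size $n-m$ and an $m\times m$ matrix $Z$ with entries in the maximal ideal. Hence $I(t-A)P$ is a proper ideal, generated by the $m^2$ minors of $Z$ of size $m-1$. A minimal prime over it has height at most $4$ and contains $I$ by Lemma \ref{minors}, so it equals $I$. Therefore $I(t-A)P=I$. Counting generators gives $m=n$, that is, $A(0)=0$.
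\end{proof}

We will use Dieudonn\'e's form of a theorem of Frobenius \cite{Die}: a linear bijection of $M_n(k)$ that maps singular matrices to singular matrices has the form $X\mapsto aXb$ or $X\mapsto aX^{\T}b$, with $a,b\in GL_n(k)$.

\begin{proposition}\label{formal}
Every isospectral matrix $A\in M_n(k[[\xi]])$ is similar over $k[[\xi]]$ to exactly one of $Y$, $Y^{\T}$ and $C$.
\end{proposition}

\begin{proof}
If $A(0)$ has a cyclic vector $v\in k^n$, then the matrix $u$ with columns $v,Av,\dots,A^{n-1}v$ is invertible, and $u^{-1}Au=C$. By Lemma \ref{origin} we may thus assume that $A(0)=0$.

Let $L$ be the linear part of $A$. The terms of lowest degree in $(\xi,t)$ give $\det(t-L)=c(t)$. Viewed as a linear map of $M_n(k)$, $L$ preserves the determinant and the trace. It is injective: if $L(X_0)=0$, then $\det(X+X_0)=\det X$ for all $X$, whereas every nonzero matrix can be made invertible by adding a singular one. Hence $L=aGb$ with $G\in\{Y,Y^{\T}\}$, and comparing traces gives $ba=1$. After a constant similarity we have $L=G$.

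Suppose that $A=G+H+\cdots$, where $H$ is homogeneous of degree $d\ge2$ and the omitted terms have higher degree. The terms of degree $n+d-1$ in $\det(t-A)=\det(t-G)$ give $\tr(\adj(t-G)H)=0$. By Proposition \ref{comm}, $H=[B,G]$, and we may take $B$ homogeneous of degree $d-1$. Then $(1+B)^{-1}A(1+B)$ agrees with $G$ up to and including degree $d$. Repeating this for $d=2,3,\dots$, we obtain a convergent product of matrices $1+B$ that conjugates $A$ to $G$.

Finally, $C$ is similar to neither $Y$ nor $Y^{\T}$, since $C(0)\ne0$. If $Y^{\T}=uYu^{-1}$, then the linear terms give $Y^{\T}=u(0)Yu(0)^{-1}$. This is impossible because transposition is not multiplicative.
\end{proof}

\section{Polynomial maps}\label{s4}

In the polynomial case, the passage from power series to the whole space is provided by the divisor class group of $k[\xi][Y]$. Recall that the class group $\Cl(S)$ of a Noetherian normal domain $S$ classifies its reflexive modules of rank one up to isomorphism. If $S=\bigoplus_{i\ge0}S_i$ is graded and $S_0$ is a field, then a theorem of Samuel says that $\Cl(S)\to\Cl(S_{S_+})$ is bijective \cite[Corollary 10.3]{Fos}.

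\begin{theorem}\label{pol}
If $A\in M_n(k[\xi])$ has the same characteristic polynomial as $Y$, then $A=uGu^{-1}$ for some $u\in GL_n(k[\xi])$ and exactly one $G\in\{Y,Y^{\T},C\}$.
\end{theorem}

\begin{proof}
The ring $S=k[\xi,t]/(c(t))$ is graded. It is a domain because the generic determinant is irreducible, and it is normal by Lemma \ref{cent}. Let $E_A$ be $k[\xi]^n$, made into an $S$-module by letting $t$ act as $A$. Both $E_A$ and $S$ are free of rank $n$ over $k[\xi]$. Hence $E_A$ is a maximal Cohen--Macaulay $S$-module of rank one, and in particular it is reflexive.

By Proposition \ref{formal}, there is exactly one $G\in\{Y,Y^{\T},C\}$ for which the linear equation $Av=vG$ has a solution $v\in GL_n(k[[\xi]])$. By flatness, $v=\sum_jf_jv_j$, where $f_j\in k[[\xi]]$ and the $v_j\in M_n(k[\xi])$ are solutions. The polynomial solution $\sum_jf_j(0)v_j$ has the invertible constant term $v(0)$. It thus defines a homomorphism $E_G\to E_A$ that becomes an isomorphism after localizing at $S_+$. By Samuel's theorem, $E_G\cong E_A$. The matrix of an isomorphism is the required $u$.
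\end{proof}

Theorem \ref{pol} can also be derived from the description of the Cohen--Macaulay divisor classes of determinantal rings in \cite[Chapters 8 and 9]{BV}. The route through Section \ref{s3} is the one that serves for holomorphic maps as well.

\section{Holomorphic maps}\label{s5}

Let $U\subseteq M_n$ be a pseudoconvex domain that is star-shaped about $0$, and put
$$W=\{(X,s)\in U\times\C\mid sX\in U\}.$$
This open set contains $U\times[0,1]$. It is Stein, since $(X,s)\mapsto(X,s,sX)$ identifies it with a closed submanifold of $U\times\C\times U$. The next lemma combines Proposition \ref{comm} with Moser's homotopy method \cite{Mos}.

\begin{lemma}\label{moser}
Let $\Phi:W\to M_n$ be holomorphic, and suppose that $\det(t-\Phi(X,s))=\det(t-X)$ on $W$. Then there is a holomorphic map $u:U\to GL_n(\C)$ such that $\Phi(X,1)=u(X)\Phi(X,0)u(X)^{-1}$ for all $X\in U$.
\end{lemma}

\begin{proof}
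Differentiating the assumption with respect to $s$ gives
$$\tr\bigl(\adj(t-\Phi)\,\partial_s\Phi\bigr)=0.$$
Apply Proposition \ref{comm} to the germs at each point of $W$. It shows that $\partial_s\Phi$ is a section of the image of the sheaf homomorphism $M_n(\mathcal O_W)\to M_n(\mathcal O_W)$, $B\mapsto[B,\Phi]$. The kernel of this homomorphism is coherent, so its first cohomology vanishes by Cartan's Theorem B. Hence $\partial_s\Phi=[B,\Phi]$ for a holomorphic map $B$ defined on all of $W$.

For $X\in U$, solve the linear differential equation
$$\partial_sv(X,s)=B(X,s)v(X,s),\qquad v(X,0)=1,\qquad 0\le s\le1.$$
The solution exists on the whole interval, is invertible, and depends holomorphically on $X$. Since
$$\partial_s(v^{-1}\Phi v)=v^{-1}\bigl(\partial_s\Phi-[B,\Phi]\bigr)v=0,$$
we can take $u(X)=v(X,1)$.
\end{proof}

We now identify $Y$, $Y^{\T}$ and $C$ with the maps $X\mapsto X$, $X\mapsto X^{\T}$ and $X\mapsto C(X)$. When $F(0)=0$, the homotopy in the following proof is the usual rescaling $s^{-1}F(sX)$, which also appears in \cite{Kos2}.

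\begin{theorem}\label{hol}
Let $U\subseteq M_n$ be a pseudoconvex domain that is star-shaped about $0$, and let $F:U\to M_n$ be holomorphic and spectrum-preserving. Then there is a holomorphic map $u:U\to SL_n(\C)$ such that
$$F(X)=u(X)G(X)u(X)^{-1}\quad\mbox{for all $X\in U$,}$$
where $G(X)$ is one of $X$, $X^{\T}$ and $C(X)$. The choice among the three is determined by $F$, and the third occurs if and only if $F(0)\ne0$.
\end{theorem}

\begin{proof}
By Proposition \ref{formal}, the Taylor series of $F$ at $0$ equals $vGv^{-1}$ for exactly one $G\in\{Y,Y^{\T},C\}$ and some $v\in GL_n(\C[[\xi]])$. This already gives the last assertion. Write $v=v(0)\exp b$ with $b(0)=0$, and let $b_1$ be the sum of the terms of $b$ of degree at most $n$. Then $v_1=v(0)\exp b_1$ is an entire map into $GL_n(\C)$ that agrees with $v$ up to degree $n$. Replacing $F$ by $v_1^{-1}Fv_1$, we may assume that $F-G$ vanishes to order at least $n+1$ at $0$.

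Put $\rho(s)=1$ if $G\ne C$, and $\rho(s)={\rm diag}(1,s,\dots,s^{n-1})$ if $G=C$. As $c_i$ is homogeneous of degree $i$, in all three cases
$$s^{-1}\rho(s)G(sX)\rho(s)^{-1}=G(X).$$
For $(X,s)\in W$ with $s\ne0$, define
\begin{align*}
\Phi(X,s)&=s^{-1}\rho(s)F(sX)\rho(s)^{-1}\\
&=G(X)+s^{-1}\rho(s)\,(F-G)(sX)\,\rho(s)^{-1}.
\end{align*}
The entries of $(F-G)(sX)$ are divisible by $s^{n+1}$, and in the last term they are multiplied by powers $s^j$ with $j\ge-n$. Therefore $\Phi$ extends holomorphically to $W$, with $\Phi(X,0)=G(X)$. Also $\Phi(X,1)=F(X)$, and $\Phi(X,s)$ has the same characteristic polynomial as $X$. Lemma \ref{moser} now gives $u:U\to GL_n(\C)$. Since $U$ is simply connected, we can divide $u$ by a holomorphic $n$th root of its determinant.
\end{proof}

By Lemma \ref{cent}, $u$ is unique up to a right factor $\sum_{i<n}\mu_i(X)G(X)^i$ of determinant $1$, with holomorphic coefficients $\mu_i$. The theorem also shows that either $F(X)$ is similar to $X$ for every $X$, or all values of $F$ are cyclic.

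\section{Automorphisms of the spectral ball}\label{s6}

The domain $\Omega_n$ is star-shaped about $0$. It is pseudoconvex, because the logarithm of the spectral radius is plurisubharmonic \cite{Ves}. Each automorphism of the unit disc acts on $\Omega_n$ as a M\"obius map
$$m(X)=\gamma(X-a)(1-\bar aX)^{-1},\qquad |a|<1=|\gamma|.$$
Besides the result of Ransford and White recalled in the introduction, we use two known facts. For every automorphism $F$ of $\Omega_n$ there is a M\"obius map $m$ with $\sigma(F(X))=\sigma(m(X))$ for all $X$ \cite{RW,EZ}. Every proper holomorphic self-map of $\Omega_n$ is an automorphism \cite{Zwo}.

\begin{theorem}\label{ball}
Let $F:\Omega_n\to\Omega_n$ be holomorphic.
\begin{enumerate}
\item[(a)] If $F(0)=0$ and $F'(0)={\rm id}$, then there is a holomorphic map $u:\Omega_n\to SL_n(\C)$ such that $u(0)=1$ and $F(X)=u(X)Xu(X)^{-1}$ for all $X\in\Omega_n$.
\item[(b)] If $F$ is an automorphism (or merely proper), then there are a M\"obius map $m$ and a holomorphic map $u:\Omega_n\to SL_n(\C)$ such that either
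$$F(X)=u(X)m(X)u(X)^{-1}\quad\mbox{or}\quad F(X)=u(X)m(X)^{\T}u(X)^{-1}$$
holds on all of $\Omega_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (a), $F$ preserves the spectrum by \cite{RW}, so Theorem \ref{hol} applies. As $F(0)=0$, we have $G\ne C$, and $F'(0)X=u(0)G(X)u(0)^{-1}$. This is the identity map only if $G(X)=X$ and $u(0)$ is scalar. It remains to divide $u$ by $u(0)$.

In (b), choose $m$ so that $m^{-1}\circ F$ preserves the spectrum. This map is onto $\Omega_n$, so it takes the noncyclic value $0$. Hence $G\ne C$ in Theorem \ref{hol}. The conclusion follows because $m$ commutes with similarities and with transposition.
\end{proof}

Kosi\'nski \cite{Kos2} asked whether a map that is locally a holomorphic conjugation must be one globally, provided its domain $U$ is topologically simple, say $H^1(U,\mathcal O)=H^2(U,\mathbb Z)=0$. Theorem \ref{hol} gives a positive answer for the domains considered there, since a local conjugation at $0$ forces $G(X)=X$. In general the answer is negative, even for convex domains.

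\begin{example}
Let $U=\{X\in M_2\mid \|X\|<1,\ {\rm Re}(x_{11}-x_{22})>0\}\subset\Omega_2$, where $\|\cdot\|$ is the operator norm. No matrix in $U$ is scalar, so all of them are cyclic. Locally, both $X$ and $X^{\T}$ are therefore holomorphically similar to $C(X)$, and transposition is locally a holomorphic conjugation on $U$.

Suppose that $X^{\T}=u(X)Xu(X)^{-1}$ for a continuous map $u:U\to GL_2(\C)$. For $(b,\mu)$ on the sphere $\{(b,\mu)\in\C\times\mathbb R\mid |b|^2+\mu^2=1\}$, the matrix
$$X_b=\frac13\begin{pmatrix}1&b\\-\bar b&-1\end{pmatrix}$$
lies in $U$ and has the eigenvalue $\mu/3$. The corresponding eigenline has slope $-\bar b/(1+\mu)$ for $X_b$, and $b/(1+\mu)$ for $X_b^{\T}$; both slopes are $\infty$ when $\mu=-1$. These are two homeomorphisms of the sphere onto $\mathbb P^1$, of opposite degrees. However, $u(X_b)$ carries the first eigenline to the second, and $b\mapsto u(X_b)$ is homotopic to the constant map $1$ because it is defined on a disc. The degrees are thus equal, a contradiction.
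\end{example}

\section{Simple Lie algebras}\label{s7}

Let $\g$ be a complex simple Lie algebra of dimension $N$ and rank $\ell$, with adjoint group $\Gamma$ and Cartan subalgebra $\mathfrak t$. Let $p=(p_1,\dots,p_\ell)$ be a system of homogeneous generators of $\C[\g]^\Gamma$. Gradients are taken with respect to the Killing form. We need the following known facts.

\begin{enumerate}
\item[(i)] An element $x$ is regular (its centralizer has dimension $\ell$) if and only if $dp_x$ has rank $\ell$. In that case the $\nabla p_i(x)$ form a basis of its centralizer \cite{Kost}.
\item[(ii)] Let $e,h,f$ be a principal $\mathfrak{sl}_2$-triple. Every regular nilpotent element is conjugate to $e$, the action map $\Gamma\times(e+\g^f)\to\g$ is a submersion, and $p$ maps $e+\g^f$ isomorphically onto $\C^\ell$ \cite{Kost}. We write $\kappa(x)$ for the point of $e+\g^f$ with $p(\kappa(x))=p(x)$.
\item[(iii)] The set $D$ of nonregular elements is the union of the irreducible cones $D_\alpha=\overline{\Gamma\cdot\ker\alpha}$, where $\alpha\in\mathfrak t^*$ runs over the roots. Each $D_\alpha$ has codimension $3$ \cite{Ste,Vel}. The nonregular nilpotent elements form an irreducible variety of dimension $N-\ell-2$ \cite[Section 4.2]{CM}.
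\item[(iv)] The group of linear maps of $\g$ that preserve $p$ contains $\Gamma$ with index $2$ \cite{Sch}. The other coset is $\Gamma\tau$, where $-\tau$ is a Chevalley involution.
\end{enumerate}

For $\mathfrak{sl}_n$ one can take $\tau(x)=x^{\T}$, and $\kappa$ plays the role of the companion matrix.

Let $R$ be the ring of holomorphic germs at a point of $\g$ or of $\g\times\C$, and let $x\in R\otimes\g$ be the projection onto $\g$. For $A\in R\otimes\g$ with $p(A)=p(x)$, consider the complex
$$K(A):\qquad 0\to R^\ell\xrightarrow{\ \nabla p(A)\ }R\otimes\g\xrightarrow{\ \ad A\ }R\otimes\g\xrightarrow{\ dp_A\ }R^\ell,$$
and let $Q(A)$ be the cokernel of the last map. The next lemma replaces Lemma \ref{cent} and Proposition \ref{comm}. For $A=x$ it is due to Kostant and Dixmier \cite{Kost,Dix}.

\begin{lemma}\label{res}
$K(A)$ is a free resolution of $Q(A)$, and $Q(A)$ is a quotient of $Q(x)$.
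\end{lemma}

\begin{proof}
By the chain rule, $dp_x=dp_A\circ\partial_xA$, which gives the second assertion. By (i) and (iii), $Q(x)$ vanishes at every prime $\p$ of height at most $2$, and hence so does $Q(A)$. Thus $A$ is regular over the residue field of $\p$. Over this field, (i) and the skew-symmetry of $\ad A$ show that the complex is exact, with $dp_A$ onto. So $K(A)_\p$ is split exact. By the acyclicity lemma \cite{PS}, a complex of finite free modules of length $3$ over a regular ring is acyclic once it is acyclic at all primes of height at most $2$.
\end{proof}

\begin{lemma}\label{lieorigin}
If $F$ is a germ at $0$ of a holomorphic map $\g\to\g$ with $p\circ F=p$, then $F(0)$ is either zero or regular nilpotent.
\end{lemma}

\begin{proof}
The element $F(0)$ is nilpotent. Assume that it is not regular, and let $R$ be the ring of germs at $0$. We will show that the surjection $Q(x)\to Q(F)$ is an isomorphism.

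As in Lemma \ref{origin}, the homogeneous prime ideal of $D_\alpha$ extends to a prime $\p_\alpha$ of $R$. The module $Q(x)$ has support $D$ and projective dimension at most $3$, so its associated primes are the $\p_\alpha$. It therefore suffices to prove that, at each $\p_\alpha$, the module $Q(x)$ has length one and $Q(F)$ is nonzero.

Choose $y\in\ker\alpha$ on which no root other than $\pm\alpha$ vanishes. Its centralizer is $\ker\alpha\oplus\mathfrak s$, with $\mathfrak s\cong\mathfrak{sl}_2$. The map
$$(v,z,w)\mapsto\exp(\ad v)(z+w),\qquad v\in[\g,y],\ z\in\ker\alpha,\ w\in\mathfrak s,$$
gives local coordinates near $y$. The stabilizer of $y$ in the Weyl group is generated by the reflection in $\alpha$. Hence, after a local change of coordinates in $\C^\ell$, the map $p$ becomes $(v,z,w)\mapsto(z,q(w))$, where $q$ is the Killing form of $\mathfrak s$. Near $y$ the cokernel of $dp$ is thus the structure sheaf of the smooth variety $w=0$. So this cokernel has length one at the generic point of $D_\alpha$, and $Q(x)$ has length one at $\p_\alpha$.

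Next, $\Delta_\alpha=p(D_\alpha)=p(\ker\alpha)$ is an irreducible hypersurface, and $\Delta_\alpha=\Delta_\beta$ only if $D_\alpha=D_\beta$. The fiber of $D_\alpha\to\Delta_\alpha$ over $0$ is nonempty and has dimension at least $(N-3)-(\ell-1)$. By (iii), it consists of all the nonregular nilpotent elements. In particular $F(0)\in D_\alpha$, so the germ $F^{-1}(D_\alpha)$ at $0$ is nonempty, of codimension at most $3$. This germ lies in $F^{-1}(D)$, the support of $Q(F)$, and hence in $D$. It must therefore contain the germ of some $D_\beta$. Since $p\circ F=p$, we get $\Delta_\beta\subseteq\Delta_\alpha$, whence $D_\beta=D_\alpha$. Thus $Q(F)$ is nonzero at $\p_\alpha$, and $Q(F)\cong Q(x)$.

All maps in $K(x)$ vanish at $0$, so ${\rm Tor}_1^R(Q(x),\C)$ has dimension $N$. Computing the same space from $K(F)$, we see that its dimension is at most $N-{\rm rank}\,\ad F(0)$. Hence $F(0)=0$.
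\end{proof}

\begin{theorem}\label{lie}
Let $U\subseteq\g$ be a pseudoconvex domain that is star-shaped about $0$, and let $F:U\to\g$ be a holomorphic map with $p\circ F=p$. Then $F$ has exactly one of the forms
$$F(x)=u(x)\cdot x,\qquad F(x)=u(x)\cdot\tau(x),\qquad F(x)=u(x)\cdot\kappa(x),$$
where $u:U\to\Gamma$ is holomorphic.
\end{theorem}

\begin{proof}
Define $W\subseteq\g\times\C$ as in Section \ref{s5}, and let $\Phi:W\to\g$ be holomorphic with $p(\Phi(x,s))=p(x)$. Then $dp_\Phi(\partial_s\Phi)=0$. By Lemma \ref{res} and Theorem B, $\partial_s\Phi=[B,\Phi]$ for a holomorphic map $B:W\to\g$. The solution of $\partial_sv=(\ad B)v$, $v(x,0)=1$, takes values in $\Gamma$. As in Lemma \ref{moser}, it satisfies $\Phi(x,1)=v(x,1)\cdot\Phi(x,0)$. It remains to choose $\Phi$.

If $F(0)=0$, take $\Phi(x,s)=s^{-1}F(sx)$. Then $\Phi(\,\cdot\,,0)=F'(0)$ is a linear map preserving $p$, so it lies in $\Gamma\cup\Gamma\tau$ by (iv). This gives the first or the second form.

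Otherwise $F(0)$ is regular nilpotent, by Lemma \ref{lieorigin}. By (ii), near $0$ we have $F(x)=v(x)\cdot\kappa(x)$ for a holomorphic germ $v$ with values in $\Gamma$. Let $\rho:\C^*\to\Gamma$ be the one-parameter subgroup generated by $h/2$. It acts on $\g$ with eigenvalues $s^j$, where $|j|<r$ for some integer $r$. Truncating the logarithm of $v(0)^{-1}v$ as in the proof of Theorem \ref{hol}, we may assume that $F-\kappa$ vanishes to order at least $r+1$ at $0$. The map $s^{-1}\rho(s)$ preserves $e+\g^f$, so $s^{-1}\rho(s)\cdot\kappa(sx)=\kappa(x)$. Hence $\Phi(x,s)=s^{-1}\rho(s)\cdot F(sx)$ extends holomorphically to $W$, with $\Phi(x,0)=\kappa(x)$. This gives the third form.

The three forms are distinguished by $F(0)$ and by the coset of $\Gamma$ that contains $F'(0)$.
\end{proof}

For linear $F$, Theorem \ref{lie} reduces to the result (iv) used in its proof. Two questions are not answered here. Theorem \ref{ball} gives the form of every automorphism of $\Omega_n$, but it does not say which maps $u$ produce bijections. We also do not know whether, for every simple $\g$, the map $u$ in Theorem \ref{lie} can be chosen polynomial whenever $F$ is.

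\end{document}
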